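\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\def\m{\mathfrak m}
\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\GG{\mathbb G}
\def\NN{\mathbb N}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\calA{\mathcal A}
\def\calE{\mathcal E}
\def\calO{\mathcal O}
\def\calP{\mathcal P}
\def\crys{\mathrm{crys}}

\begin{document}
\title{A Barth-Larsen theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
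\maketitle

\section{Introduction}

Throughout, $K$ is an algebraically closed field of characteristic $p>0$, and
varieties are reduced and irreducible. We prove that the theorem of Barth and
Larsen on Picard groups remains true over $K$:

\begin{theorem}\label{picard}
Let $X\subsetneq\PP^n_K$ be a projective variety of dimension $d$ which is
smooth or, more generally, normal and locally a complete intersection. If
$2d\ge n+2$, then $\Pic X$ is freely generated by $\calO_X(1)$.
\end{theorem}

The part of the proof that is special to characteristic $p$ works for all
normal varieties, and under a weaker inequality:

\begin{theorem}\label{first}
Let $X\subsetneq\PP^n_K$ be a normal projective variety of dimension $d$, with
$2d>n$. Then:
\begin{enumerate}
\item $H^1(X,\calO_X)=0$, and $H^1(X,L^{-1})=0$ for each ample line bundle $L$.
\item Each torsor over $X$ under a finite $K$-group scheme is trivial.
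\item $\Pic X$ is torsion-free, and $\calO_X(1)$ is not an $\ell$-th power for
any $\ell>1$.
\end{enumerate}
\end{theorem}

Neither inequality can be weakened, see \S\ref{consequences}. In higher degrees
we obtain the following forms of the Kodaira-Nakano and Barth theorems:

\begin{theorem}\label{hodge}
Let $X\subsetneq\PP^n_K$ be a smooth projective variety of dimension $d$ and
codimension $c$, and let $m\ge 0$ be an integer with $mc<d$. Then:
\begin{enumerate}
\item $H^b(X,\Omega^a_X(-j))=0$ whenever $j\ge 1$ and $a+b\le m$.
\item The restriction $H^b(\PP^n,\Omega^a_{\PP^n})\to H^b(X,\Omega^a_X)$ is
bijective for $a+b\le m$, and injective for $a+b=m+1$.
\item The restriction maps on de~Rham cohomology, and on integral crystalline
cohomology, are bijective in degrees at most $m$ and injective in degree $m+1$.
Moreover, $H^{m+1}_\crys(X/W(K))$ is torsion-free.
\end{enumerate}
\end{theorem}

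No condition is placed on $p$ or on the degree of $X$, and $X$ is not assumed
to lift modulo $p^2$. The model for these statements is the following theorem:

\begin{theorem}\cite{Barth,BL,Larsen}\label{complex}
Let $X\subset\PP^n_\CC$ be a smooth projective variety of dimension $d$. Then
$H^i(\PP^n,\ZZ)\to H^i(X,\ZZ)$ is bijective for $i\le 2d-n$. If $2d>n$, then
$X$ is simply connected, and if $2d\ge n+2$, then $\calO_X(1)$ generates
$\Pic X$.
\end{theorem}

For algebraic treatments in characteristic zero, see Ogus \cite{Ogus} and the
survey \cite{Hartshorne}. Several parts of Theorem~\ref{complex} have long been
available in characteristic $p$. Hartshorne and Speiser \cite{HS} dealt with the
Frobenius stable part of $H^i(X,\calO_X)$, Fulton and Hansen \cite{FH} with
\'etale covers, Speiser \cite{Speiser} with the rank of the Picard group, and
Lyubeznik \cite{Ly-etale} with \'etale cohomology and Picard groups away from
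$p$. For smooth $X$ with $2d\ge n+2$, these results show that
$\Pic X/\ZZ\,\calO_X(1)$ is a finite $p$-group. To our knowledge, it has
remained open whether this group is zero, and whether the Picard scheme of $X$
is reduced. Theorems~\ref{picard} and \ref{first} answer both questions. The
usual tools are missing here: Kodaira vanishing fails in characteristic $p$,
\cite{Raynaud}, as does the Lefschetz theorem for torsors under finite group
schemes, \cite{BH}.

Our method comes from the paper of Singh and Walther \cite{SW}, where the
following is proved by elementary means:

\begin{theorem}\cite[Theorem~3.4, Corollary~4.2]{SW}\label{sw}
Let $R$ be an $\NN$-graded domain, finitely generated over $R_0=K$, with
$\dim R\ge 2$ and homogeneous maximal ideal $\m$. Then each element of
$H^1_\m(R)$ is killed by a power of Frobenius. Consequently $H^1_\m(R)=0$ if $R$
is $F$-pure.
\end{theorem}

Their observation is that a class which survives all powers of Frobenius
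satisfies a separable additive equation, and that solving this equation makes
the class a coboundary. Vanishing follows once Frobenius is known to be
injective. We run this argument on higher local cohomology modules of the cone
over $X$. That cone is rarely $F$-pure. In its place we use the fact that, in
small codimension, many tangent spaces of $X$ pass through a common point; this
forces Frobenius to be injective in nonpositive degrees.

Other ingredients also have a history. The vanishing of $1$-forms for $2d>n$ is
due to Schneider \cite{Schneider} over $\CC$, and the proof by means of tangent
spaces to Bogomolov and De Oliveira \cite{BD}. The link between $1$-forms and
$p$-torsion goes back to Cartier and Serre, \cite{Serre}. Over $\CC$, Brotbek
\cite{Brotbek} proved a vanishing theorem for products of symmetric powers which
is the counterpart of Theorem~\ref{tensor}. The Cartier operator is used in the
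manner of Hara \cite{Hara}.

Theorem~\ref{hodge} falls short of Barth's range $m\le 2d-n$ when $c\ge 2$ and
$d\ge c+2$, and we do not know whether it holds in that full range.

\section{Preliminary remarks}

\noindent {\bf Notation:} From now on, $X\subsetneq\PP^n_K$ is a projective
variety of dimension $d$ and codimension $c=n-d$, so that $2d>n$ reads $d>c$.
Its smooth locus is $X^\circ$, and its homogeneous coordinate ring is
$R=K[x_0,\dots,x_n]/I$, with homogeneous maximal ideal $\m$. We set
$U=\Spec R\setminus\{\m\}$, and write $\nu:U\to X$ for the projection, so that
$\nu_*\calO_U=\bigoplus_{j\in\ZZ}\calO_X(j)$. For a coherent sheaf $\calE$, we
put $\PP(\calE)=\Proj\Sym\calE$. Cohomology in negative degrees is zero.

\begin{defn}
If $L$ is a line bundle on $X$, taking $p$-th powers of sections gives additive
maps
$$
F:H^b(X,L)\to H^b(X,L^p).
$$
A class is \emph{$F$-torsion} if some iterate of $F$ sends it to zero. For
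$b\ge 1$, the sum of these maps over all $L=\calO_X(j)$ is the usual Frobenius
action on $H^{b+1}_\m(R)$.
\end{defn}

\begin{defn}
The sheaf $\nu_*\Omega_U$ is graded; let $\calP$ be its component of degree one.
The component of degree zero is then $\calP(-1)$, and
$\Omega_U=\nu^*(\calP(-1))$ as graded sheaves. Where $x_i\neq 0$, we have
$\calP(-1)=\Omega_X\oplus\calO_X\,dx_i/x_i$. Contraction with the Euler
derivation thus gives a locally split exact sequence
\begin{equation}\label{euler}
0\to\Omega_X\to\calP(-1)\to\calO_X\to 0.
\end{equation}
In particular, $\calP$ is locally free of rank $d+1$ on $X^\circ$. The sections
$dx_0,\dots,dx_n$ generate $\calP$, and define a closed embedding
$\PP(\calP)\subseteq X\times\PP^n$. The fiber of $\PP(\calP)$ over a point of
$X^\circ$ is the projective tangent space at that point.
\end{defn}

\begin{prop}\label{forms}
Suppose $d>c$, and let $L$ be a nef line bundle on $X$. Then each global section
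of $\calP(-1)\otimes L^{-1}$, and hence each global section of
$\Omega_X\otimes L^{-1}$, restricts to zero on $X^\circ$.
\end{prop}

\begin{proof}
Let $Y$ be the closure of $\PP(\calP|_{X^\circ})$ in $\PP(\calP)$. It is a
variety of dimension $2d$, with projections $\pi:Y\to X$ and $\tau:Y\to\PP^n$.
By way of the surjection $\pi^*\calP\to\tau^*\calO(1)$, a section $s$ of
$\calP(-1)\otimes L^{-1}$ yields a section $s'$ of
$$
M=\tau^*\calO(1)\otimes\pi^*(L^{-1}(-1)).
$$
Each component of each fiber of $\tau$ has dimension at least $2d-n>0$, so each
closed point of $Y$ lies on a complete curve contracted by $\tau$. Such a curve
is embedded in $X$ by $\pi$. Hence $M$ has negative degree on it, and $s'$
vanishes along it. As $Y$ is reduced, $s'=0$. Over $X^\circ$ one has
$\pi_*\tau^*\calO(1)=\calP$, so $s$ is zero there.
\end{proof}

The next statement is essentially that of Fulton and Hansen \cite{FH}; we
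include the argument since we need it for the cone as well.

\begin{prop}\label{etale}
Suppose $X$ is normal and $d>c$. Then each nonempty finite \'etale cover of $X$
has a section, and $\calO_X(1)$ is not an $\ell$-th power for any $\ell>1$ prime
to~$p$.
\end{prop}

\begin{proof}
Let $X'\to X$ be a connected finite \'etale cover of degree $e$, and let $L$ be
a line bundle on $X'$ with $L^\ell\cong\calO_{X'}(1)$, where $p\nmid\ell$. It
suffices to show that $e\ell=1$.

Since $X'$ is normal and connected, $R'=\bigoplus_{j\ge 0}H^0(X',L^j)$ is a
graded domain. It is finite over $R$, and its punctured spectrum $U'$ is finite
\'etale of degree $e\ell$ over $U$. The domain $R'\otimes_KR'$ has dimension
$2d+2$, and $R'\otimes_RR'$ is its quotient by the $n+1$ homogeneous elements
$x_i\otimes 1-1\otimes x_i$. As $n+1\le 2d$, Theorem~\ref{connectedness} shows
that $\Proj(R'\otimes_RR')$ is connected, and therefore so is the punctured
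spectrum $U'\times_UU'$. The diagonal is open and closed in $U'\times_UU'$, so
it is the whole space. Thus $U'\to U$ has degree one.
\end{proof}

\begin{remark}\label{roots}
Suppose $X$ is normal, and let $h$ be a regular function on an open subset. If
$dh$ vanishes at the generic point, then $h$ is a $p$-th power in the function
field, because $K$ is perfect. By normality, $h^{1/p}$ is regular wherever $h$
is.
\end{remark}

\section{Main results}\label{main}

We begin with the argument of \cite[Theorem~3.1]{SW}, moved from $H^1_\m(R)$ to
the degree zero part of $H^2_\m(R)$.

\begin{prop}\label{torsion1}
If $X$ is normal and $d>c$, then each element of $H^1(X,\calO_X)$ is
$F$-torsion.
\end{prop}

\begin{proof}
Assume that $\eta$ is not $F$-torsion. The classes $F^e(\eta)$ are nonzero and
linearly dependent over $K$. Replacing $\eta$ by the first iterate that occurs
in a relation, we get
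$$
F^e(\eta)+r_1F^{e-1}(\eta)+\dots+r_e\eta=0
$$
with $e\ge 1$, $r_i\in K$, and $r_e\neq 0$. Put
$\varphi(T)=T^{p^e}+r_1T^{p^{e-1}}+\dots+r_eT$, and represent $\eta$ by a
cocycle $(g_{\alpha\beta})$ on an affine open cover $(X_\alpha)$. The relation
says that $\varphi(g_{\alpha\beta})=h_\alpha-h_\beta$ for certain
$h_\alpha\in\calO(X_\alpha)$.

Since $\varphi$ is monic with derivative $r_e$, the equation
$\varphi(T_\alpha)=h_\alpha$ defines a finite \'etale cover of $X_\alpha$. Since
$\varphi$ is additive, these covers are glued by
$T_\alpha=T_\beta+g_{\alpha\beta}$ to a finite \'etale cover of $X$. By
Proposition~\ref{etale} it has a section, given by functions
$t_\alpha\in\calO(X_\alpha)$ with $g_{\alpha\beta}=t_\alpha-t_\beta$. Hence
$\eta=0$, a contradiction.
\end{proof}

The following lemma is our substitute for $F$-purity. In it, $F^*$ denotes
pullback along the absolute Frobenius of $X$.

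\begin{lemma}\label{descent}
Suppose $X$ is normal and $d>c$.
\begin{enumerate}
\item If $L$ is nef, then $F:H^1(X,L^{-1})\to H^1(X,L^{-p})$ is injective.
\item If $\calE$ is a vector bundle and $F^*\calE$ is trivial, then $\calE$ is
trivial.
\item The line bundle $\calO_X(1)$ is not a $p$-th power.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(X_\alpha)$ be an affine open cover trivializing the bundles in question.

(1) Let $(g_{\alpha\beta})$ be a cocycle for $L^{-1}$ with
$g_{\alpha\beta}^p=h_\alpha-h_\beta$, where $h_\alpha\in L^{-p}(X_\alpha)$. The
transition functions of $L^{-p}$ are $p$-th powers, so differentiating in the
local trivializations defines a connection $\nabla$ on $L^{-p}$, which kills
$p$-th powers of sections of $L^{-1}$. The $\nabla h_\alpha$ therefore glue to a
global section of $\Omega_X\otimes L^{-p}$. It vanishes on $X^\circ$ by
Proposition~\ref{forms}, so Remark~\ref{roots} gives $h_\alpha=t_\alpha^p$ with
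$t_\alpha\in L^{-1}(X_\alpha)$. Then $g_{\alpha\beta}=t_\alpha-t_\beta$.

(2) Let $g_{\alpha\beta}$ be transition matrices for $\calE$, and write
$g^{(p)}$ for the matrix of $p$-th powers of the entries of $g$. By hypothesis,
$g_{\alpha\beta}^{(p)}=h_\alpha h_\beta^{-1}$ for invertible matrices $h_\alpha$
over $\calO(X_\alpha)$. The matrices $h_\alpha^{-1}dh_\alpha$ agree on overlaps,
so their entries are global sections of $\Omega_X$, and vanish on $X^\circ$.
Hence $h_\alpha=t_\alpha^{(p)}$ for matrices $t_\alpha$ over $\calO(X_\alpha)$.
These are invertible, and $g_{\alpha\beta}=t_\alpha t_\beta^{-1}$.

(3) Otherwise $\calO_X(1)$ has local generators $u_\alpha$ such that each
$u_\alpha/u_\beta$ is a $p$-th power. View $u_\alpha$ as a unit of degree one on
$\nu^{-1}(X_\alpha)$. The forms $du_\alpha/u_\alpha$ glue to a global section of
$\calP(-1)$ which maps to $1$ in (\ref{euler}), contrary to
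Proposition~\ref{forms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{first}]
(1) Each element of $H^1(X,\calO_X)$ is $F$-torsion by
Proposition~\ref{torsion1}. If $L$ is ample, then $H^1(X,L^{-q})=0$ for
$q\gg 0$ by the lemma of Enriques-Severi-Zariski, as $X$ is normal and
$d\ge 2$. In both cases Lemma~\ref{descent}~(1) gives the vanishing.

(2) Let $f:Y\to X$ be a torsor under a finite group scheme $G$, with identity
component $G^0$. The finite \'etale cover $Y/G^0\to X$ has a section, whose
inverse image in $Y$ is a $G^0$-torsor. We may therefore assume that $G=G^0$.

Choose $q=p^e$ such that all elements of the augmentation ideal of $G$ have
$q$-th power zero. Since $Y\times_XY\cong Y\times G$, each local section $y$ of
$\calE=f_*\calO_Y$ satisfies $y^q\otimes 1=1\otimes y^q$, and so
$y^q\in\calO_X$ by faithfully flat descent. Thus the $e$-th Frobenius of $X$
factors through $Y$. The pullback of the torsor along this Frobenius is then
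trivial, and in particular $(F^e)^*\calE$ is a trivial bundle. By
Lemma~\ref{descent}~(2), so is $\calE$. It follows that the map of algebras
$H^0(Y,\calO_Y)\otimes_K\calO_X\to\calE$ is an isomorphism, and any $K$-point of
the finite algebra $H^0(Y,\calO_Y)$ provides a section of $f$.

(3) A line bundle of order $\ell$ is associated to a $\mu_\ell$-torsor, so it is
trivial by (2). The other assertion combines Proposition~\ref{etale} and
Lemma~\ref{descent}~(3).
\end{proof}

What remains of Theorem~\ref{picard} is the rank of $\Pic X$. For this we adapt
Hartshorne's proof of Barth's theorem, \cite{Hartshorne}, with the Hodge index
theorem in the role of the hard Lefschetz theorem.

\begin{proof}[Proof of Theorem~\ref{picard}]
Let $H$ be the hyperplane class. We claim that the homomorphism
$$
\Pic X\to\ZZ,\qquad L\mapsto (L\cdot H^{d-1})
$$
is injective. Granting this, $\Pic X$ is infinite cyclic, and
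Theorem~\ref{first}~(3) shows that $\calO_X(1)$ is a generator.

Let $N$ be the normal bundle of the regular embedding $i:X\to\PP^n$. For a cycle
class $\alpha$ on $X$, one has $i^*i_*\alpha=c_c(N)\cap\alpha$ by the
self-intersection formula, \cite[Corollary~6.3]{Fulton}. Taking $\alpha=[X]$
gives
$$
c_c(N)\cap[X]=(\deg X)\,H^c\cap[X].
$$
Now suppose $(L\cdot H^{d-1})=0$, and take $\alpha=c_1(L)\cap[X]$. Cycle classes
on $\PP^n$ are determined by their degrees, so $i_*\alpha=0$. Since Chern
classes commute, we get
$$
(\deg X)\,c_1(L)H^c\cap[X]=0.
$$
As $d\ge c+2$, we may multiply by $c_1(L)H^{d-c-2}$ and conclude that
$(L^2\cdot H^{d-2})=0$. By Theorem~\ref{index}, a positive power of $L$ lies in
the identity component of the Picard scheme. That component is a reduced point,
since its tangent space $H^1(X,\calO_X)$ is zero. Hence $L$ has finite order,
and is trivial by Theorem~\ref{first}~(3).
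\end{proof}

\section{Higher cohomology}\label{higher}

In this section $X$ is smooth. As before, we prove separately that classes are
$F$-torsion and that Frobenius is injective. The first statement below is known,
see \cite{HS}, or combine \cite[Satz~1]{Faltings} with
\cite[Theorem~1.1]{Ly-dual}. We give a direct proof, based on the join
construction of Deligne that is described in \cite{FL}.

\begin{prop}\label{torsion2}
If $0<b\le d-c$, then each element of $H^b(X,\calO_X)$ is $F$-torsion.
\end{prop}

\begin{proof}
Consider the $\PP^1$-bundle $J=\PP(\calO(1,0)\oplus\calO(0,1))$ over
$X\times X$. Let $\xi$ be its tautological class, and let $H_1,H_2$ be the
pullbacks of the hyperplane class from the two factors. The coordinates on the
factors give sections $x_i'$ and $x_i''$ of $\xi$, which embed $J$ in
$X\times X\times\PP^{2n+1}$. Hence $\xi+H_1+H_2$ is ample. Let $D$ be the sum of
the two disjoint sections $\{x'=0\}$ and $\{x''=0\}$ of the bundle. Then
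$D\sim 2\xi-H_1-H_2$, and $J\setminus D=(U\times U)/\GG_m$.

The $n+1$ sections $x_i'-x_i''$ cut out the diagonal $\Delta\cong X$ of
$J\setminus D$. Let $B$ be the blow-up of $J$ along $\Delta$, with exceptional
divisor $E$. It is a smooth subvariety of $J\times\PP^n$ of dimension $2d+1$,
and the projection $\tau:B\to\PP^n$ pulls the hyperplane class $H$ back to
$\xi-E$. Therefore
$$
3E-D\ \sim\ \xi+H_1+H_2-3\tau^*H
$$
is $\tau$-ample. Since $b<2d+1-n$, Proposition~\ref{serre} provides $q>0$ with
$$
H^b(B,\calO_B(qD-3qE))=0.
$$

Given $\eta\in H^b(X,\calO_X)$, set $\zeta=p_1^*\eta-p_2^*\eta$, where
$p_1,p_2:B\to X$ are the projections. These agree on $E$, so $\zeta$ comes from
$H^b(B,\calO_B(-E))$, and $F^e(\zeta)$ comes from $H^b(B,\calO_B(-p^eE))$. If
$p^e\ge 3q$, then the inclusion $\calO_B(-p^eE)\subseteq\calO_B(qD)$ factors
through $\calO_B(qD-3qE)$. Hence $F^e(\zeta)$ maps to zero in
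$H^b(B,\calO_B(qD))$, and so also in
$$
H^b(B\setminus D,\calO)=H^b(J\setminus D,\calO)
=\bigoplus_{j\in\ZZ}H^b(X\times X,\calO(j,-j)).
$$
The summand $j=0$ shows that the two pullbacks of $F^e(\eta)$ to $X\times X$ are
equal. Restricting to $X\times\{x\}$ and using $b>0$, we find that
$F^e(\eta)=0$.
\end{proof}

To prove that Frobenius is injective on $H^b$, one needs vanishing for
differential forms in lower cohomological degrees. That vanishing will itself
come from a Frobenius argument, on a space with more differential forms. The
following class of bundles is large enough to carry the induction.

\begin{defn}
A bundle on $X$ has \emph{weight at most $w$} if it has the form
$$
\Sym^{m_1}\calP\otimes\dots\otimes\Sym^{m_a}\calP\otimes
\Lambda^{i_1}\calP\otimes\dots\otimes\Lambda^{i_r}\calP
$$
with $a+i_1+\dots+i_r\le w$. The integers $m_1,\dots,m_a\ge 0$ are arbitrary.
\end{defn}

\begin{theorem}\label{tensor}
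Let $\calE$ have weight at most $w$. If $(w+b)c<d$, then
$$
H^b(X,\calE(-j))=0\qquad\text{for all }j\ge 1.
$$
\end{theorem}

\begin{proof}
We argue by induction on $b$, for all $w$ at once, there being nothing to prove
for $b<0$. Suppose first that
$\calE=\Sym^{m_1}\calP\otimes\dots\otimes\Sym^{m_a}\calP$ with $a\le w$. Then
$\calE$ is the component of multidegree $(m_1,\dots,m_a)$ of the algebra
$\calA=\Sym(\calP^{\oplus a})$, and $p$-th powers give maps
\begin{equation}\label{frobenius}
F:H^b(X,\calA(-j))\to H^b(X,\calA(-pj)).
\end{equation}

We show that these are injective for all $j\ge 1$. Let $\rho:V\to X$ be the
relative spectrum of $\calA\otimes\nu_*\calO_U$, graded by the second factor.
Then $V$ is a vector bundle over $U$, so it is smooth, and there is a graded
exact sequence of vector bundles
$$
0\to\rho^*(\calP(-1))\to\Omega_V\to\rho^*\calP^{\oplus a}\to 0.
$$
Consequently the component of degree $-j$ of $\rho_*\Omega^i_V$ has a finite
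filtration with quotients
$$
\calA\otimes\Lambda^{i_0}\calP\otimes\dots\otimes\Lambda^{i_a}\calP
\otimes\calO_X(-j-i_0),\qquad i_0+\dots+i_a=i.
$$
Each quotient is a direct sum of negative twists of bundles of weight at most
$w+i$. If $i\ge 1$ and $i+l\le b$, then $l<b$ and $(w+i+l)c<d$, so $H^l$ of each
quotient vanishes by the inductive hypothesis. The same holds with $pj$ in place
of $j$. Proposition~\ref{cartier} now shows that (\ref{frobenius}) is injective.

Next we show that an iterate of (\ref{frobenius}) kills $H^b(X,\calE(-j))$. Let
$$
Y=\PP(\calP)\times_X\dots\times_X\PP(\calP)\ \subseteq\ X\times(\PP^n)^a,
$$
with projections $\pi$ to $X$ and $\tau$ to $(\PP^n)^a$; when $a=0$, this means
$Y=X$. The line bundle $L=\pi^*\calO_X(j)\otimes\tau^*\calO(-m_1,\dots,-m_a)$ is
$\tau$-ample. For $q=p^e$, the map $F^e$ takes $H^b(X,\calE(-j))$ into
$$
H^b\big(X,\Sym^{qm_1}\calP\otimes\dots\otimes\Sym^{qm_a}\calP
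\otimes\calO_X(-qj)\big)=H^b(Y,L^{-q}).
$$
The variety $Y$ is smooth, and
$$
\dim Y-an=d-ac>bc\ge b,
$$
so this group is zero for $e\gg 0$ by Proposition~\ref{serre}. It follows that
$H^b(X,\calE(-j))=0$.

For general $\calE$ we use a second induction, on $i_1+\dots+i_r$. Write
$\calE=\calE'\otimes\Lambda^i\calP$ with $i\ge 1$, and tensor the exact Koszul
complex
$$
0\to\Lambda^i\calP\to\Lambda^{i-1}\calP\otimes\Sym^1\calP\to
\Lambda^{i-2}\calP\otimes\Sym^2\calP\to\dots\to\Sym^i\calP\to 0
$$
with $\calE'$. We obtain a resolution $0\to\calE\to\calE^0\to\calE^1\to\cdots$,
in which each $\calE^l$ has weight at most $w$ and smaller total exterior
degree. The group $H^{b-l}(X,\calE^l(-j))$ vanishes by the second induction if
$l=0$, and by the first if $l>0$. Hence $H^b(X,\calE(-j))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hodge}]
For $a\ge 1$, the sequence (\ref{euler}) induces
\begin{equation}\label{wedge}
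0\to\Omega^a_X\to(\Lambda^a\calP)(-a)\to\Omega^{a-1}_X\to 0,
\end{equation}
and Theorem~\ref{tensor} gives
\begin{equation}\label{middle}
H^b(X,(\Lambda^a\calP)(-j))=0\qquad
\text{for }a\ge 0,\quad a+b\le m,\quad j\ge 1.
\end{equation}

(1) This follows from (\ref{wedge}) and (\ref{middle}) by induction on $a$.

(2) Suppose $0<b\le m$. The component of degree zero of $\nu_*\Omega^i_U$ is
$(\Lambda^i\calP)(-i)$. By (\ref{middle}), Proposition~\ref{cartier} applies
with $V=U$ and $j=0$, so $F$ is injective on $H^b(X,\calO_X)$. On the other hand
$b+c\le bc+1\le d$, so Proposition~\ref{torsion2} applies as well. Therefore
$H^b(X,\calO_X)=0$.

By (\ref{middle}), the connecting homomorphism
$$
H^{b-1}(X,\Omega^{a-1}_X)\to H^b(X,\Omega^a_X)
$$
of (\ref{wedge}) is bijective for $a+b\le m$, and injective for $a+b=m+1$. For
$a+b\le m$ we thus have $H^b(X,\Omega^a_X)\cong H^{b-a}(X,\calO_X)$, which is
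$K$ if $a=b$ and zero otherwise. Moreover, the iterated image of
$1\in H^0(X,\calO_X)$ in $H^a(X,\Omega^a_X)$ is nonzero for $2a\le m+1$. The
connecting maps commute with restriction from $\PP^n$, where the iterated images
of $1$ form a basis for Hodge cohomology. This proves (2).

(3) Let $C$ be the cone of $R\Gamma_\crys(\PP^n/W(K))\to R\Gamma_\crys(X/W(K))$.
It is a perfect complex, and $C\otimes^LK$ is the cone of the restriction map on
de~Rham cohomology, \cite[\S7]{BO}. By (2) and the Hodge filtration,
$H^i(C\otimes^LK)=0$ for $i\le m$, which is the assertion for de~Rham
cohomology. From the exact sequences
$$
0\to H^i(C)/pH^i(C)\to H^i(C\otimes^LK)\to H^{i+1}(C)[p]\to 0
$$
and Nakayama's lemma, we see that $H^i(C)=0$ for $i\le m$, and that $H^{m+1}(C)$
is torsion-free. As the crystalline cohomology of $\PP^n$ is free, the remaining
assertions follow.
\end{proof}

\section{Consequences and examples}\label{consequences}

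In codimension two, Theorem~\ref{picard} ties Hartshorne's complete intersection
conjecture to the splitting problem for bundles of rank two, just as over $\CC$.

\begin{cor}
If $X\subset\PP^n_K$ is smooth of codimension two and $n\ge 6$, then $X$ is the
zero scheme of a section of a vector bundle of rank two on $\PP^n_K$.
\end{cor}

\begin{proof}
By Theorem~\ref{picard}, the determinant of the normal bundle of $X$ extends to
$\PP^n$. This is the hypothesis of Serre's construction,
\cite[\S6]{Hartshorne}.
\end{proof}

For $c=1$, the next corollary is the graded case of Grothendieck's theorem that
a hypersurface which is regular in codimension three is factorial,
\cite[Expos\'e~XI]{SGA2}.

\begin{cor}\label{ufd}
Suppose $d\ge c+2$, and that the singular locus of $X$ is empty or has
codimension at least $c+3$ in $X$. Then $\Pic X^\circ$ is generated by
$\calO(1)$, and the normalization of $R$ is a unique factorization domain.
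\end{cor}

\begin{proof}
The class group of the normalization is $\Pic X^\circ/\ZZ\,\calO(1)$, so it is
enough to prove the first assertion. Let $M$ be the affine space of $t$-tuples
of linear forms, where $t=d-c-2$, and let $Z\subseteq X\times M$ be the locus
where the forms vanish. It is a vector bundle over $X$ of dimension
$\dim M+c+2$, so its part $Z^\circ$ over $X^\circ$ satisfies
$\Pic Z^\circ=\Pic X^\circ$.

Let $\Sigma$ be the union of $Z\setminus Z^\circ$ with the locus where
$f:Z\to M$ is not smooth. Over a point of $X^\circ$, the latter is the condition
that $t$ cotangent vectors be dependent, which is empty or of codimension
$d-t+1=c+3$. Hence $\Sigma$ has codimension at least $c+3$, and
$\dim\Sigma<\dim M$. In particular the generic fiber $Z_\eta$ misses $\Sigma$.
It is smooth, and geometrically connected by Theorem~\ref{connectedness}. It has
dimension $c+2$, and codimension $c$ in a linear space. The Picard group of
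$Z_\eta$ injects into that of the geometric generic fiber, so it is generated by
$\calO(1)$ by Theorem~\ref{picard}.

It remains to see that each prime divisor $D\subset Z^\circ$ which does not
dominate $M$ is principal. As $f$ is smooth at the generic point of each
divisor, $D$ dominates an irreducible hypersurface $\{g=0\}$ in $M$. For the
same reason, each component of the divisor of $g\circ f$ dominates this
hypersurface and has multiplicity one. The geometric fiber of $f$ over the
generic point of $\{g=0\}$ meets $\Sigma$ in a finite set. The complement of
that set in the fiber is smooth, and connected by Theorem~\ref{connectedness},
hence irreducible. Thus $D$ is the divisor of $g\circ f$.
\end{proof}

\begin{cor}
If $X$ is smooth and $3d>2n$, then $\Br X$ has no $p$-torsion.
\end{cor}

\begin{proof}
Let $Z^1$ be the sheaf of closed $1$-forms and $\mathcal C$ the Cartier operator.
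The $p$-torsion of $\Br X$ is the cokernel of
$\Pic X\to H^1_{\text{\'et}}(X,\calO^*/\calO^{*p})$, and there is an exact
sequence of \'etale sheaves
$$
0\to\calO^*/\calO^{*p}\xrightarrow{d\log}Z^1
\xrightarrow{1-\mathcal C}\Omega^1_X\to 0,
$$
see \cite[Chapter~III, \S4]{Milne}. Theorem~\ref{hodge} holds with $m=2$. Thus
$H^0(X,\Omega^1_X)$ and $H^0(X,\Omega^2_X)$ are zero, and
$H^1(X,\Omega^1_X)=Kh$, where $h=d\log\calO_X(1)$. Since $\Omega^1_X/Z^1$ embeds
in $\Omega^2_X$, we also have $H^1(X,Z^1)=Kh$. Now
$(1-\mathcal C)(\lambda h)=(\lambda-\lambda^{1/p})h$, so
$H^1_{\text{\'et}}(X,\calO^*/\calO^{*p})=\FF_ph$, which comes from $\Pic X$.
\end{proof}

We close with examples concerning the hypotheses of Theorems~\ref{picard} and
\ref{first}.

\begin{example}
The Segre variety $\PP^1\times\PP^2\subset\PP^5$ has $2d=n+1$ and Picard group
$\ZZ^2$. A cone over it is singular in codimension $c+2$ and is not factorial,
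so the bound in Corollary~\ref{ufd} cannot be lowered either. For a smooth plane
cubic one has $2d=n$, and all three parts of Theorem~\ref{first} fail.
\end{example}

In the next example $H^1(X,\calO_X)$ is $F$-torsion but not zero, so normality
cannot be dropped from Theorem~\ref{first}.

\begin{example}
The secant and tangent lines of $\PP^2\times\PP^2\subset\PP^8$ lie in the
determinantal cubic. Projection from a matrix of rank three therefore embeds
$\PP^2\times\PP^2$ in $\PP^7$. The image is not linearly normal, so its
homogeneous coordinate ring $A$ has $[H^1_{\m_A}(A)]_1\neq 0$. Let $R=A[z]$ and
$X=\Proj R\subset\PP^8$, in which case $d=5$ and $2d=n+2$. Then
$$
H^2_\m(R)\cong H^1_{\m_A}(A)\otimes_Kz^{-1}K[z^{-1}]
$$
is nonzero in degree zero, and it is $F$-torsion by Theorem~\ref{sw}. Hence
Frobenius has a kernel on $H^1(X,\calO_X)$, and $X$ carries a nontrivial
$\alpha_p$-torsor.
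\end{example}

\section{Appendix: Serre vanishing and the Cartier operator}\label{appendix}

This section contains two standard arguments in the forms used above, and the
statements of two theorems that we have quoted.

\begin{prop}\label{serre}
Let $\tau:Y\to T$ be a morphism of projective varieties, with $Y$ smooth, and
let $L$ be a $\tau$-ample line bundle. If $b<\dim Y-\dim T$, then
$H^b(Y,L^{-q})=0$ for all $q\gg 0$.
\end{prop}

\begin{proof}
The group is dual to $H^{\dim Y-b}(Y,\omega_Y\otimes L^q)$. For $q\gg 0$ the
higher direct images of $\omega_Y\otimes L^q$ vanish, so the latter group is
$H^{\dim Y-b}(T,\tau_*(\omega_Y\otimes L^q))$. This is zero as
$\dim Y-b>\dim T$.
\end{proof}

The following is a graded version of an argument in \cite[\S3]{Hara}.

\begin{prop}\label{cartier}
Let $\rho:V\to X$ be an affine morphism from a smooth variety, such that
$\rho_*\calO_V$ is a $\ZZ$-graded $\calO_X$-algebra. Write $\Omega^i_{[j]}$ for
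the component of degree $j$ of $\rho_*\Omega^i_V$. Fix integers $b$ and $j$, and
assume that
$$
H^l(X,\Omega^i_{[j]})=H^l(X,\Omega^i_{[pj]})=0\qquad
\text{whenever }i\ge 1\text{ and }i+l\le b.
$$
Then $F:H^b(X,\Omega^0_{[j]})\to H^b(X,\Omega^0_{[pj]})$ is injective.
\end{prop}

\begin{proof}
The exterior derivative preserves degrees. Let
$B^i\subseteq Z^i\subseteq\Omega^i_{[pj]}$ be the sheaves of exact and of closed
forms. On a smooth affine variety, the inverse Cartier operator
$$
f\,dg_1\wedge\dots\wedge dg_i\ \longmapsto\
f^p(g_1\cdots g_i)^{p-1}\,dg_1\wedge\dots\wedge dg_i
$$
is an additive bijection from $i$-forms to closed $i$-forms modulo exact ones,
\cite[Theorem~7.2]{Katz}. It multiplies degrees by $p$. Applying it over the
affine open subsets of $X$, we obtain exact sequences of sheaves of Abelian
groups
$$
0\to B^i\to Z^i\to\Omega^i_{[j]}\to 0,\qquad
0\to Z^i\to\Omega^i_{[pj]}\to B^{i+1}\to 0.
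$$
Let $i\ge 1$. By the hypothesis, $H^{b-i}(X,B^i)$ injects into $H^{b-i}(X,Z^i)$,
which is a quotient of $H^{b-i-1}(X,B^{i+1})$. Descending induction from $i=b+1$
gives $H^{b-1}(X,B^1)=0$. For $i=0$ the two sequences combine to
$$
0\to\Omega^0_{[j]}\xrightarrow{\ F\ }\Omega^0_{[pj]}\to B^1\to 0,
$$
and the injectivity follows.
\end{proof}

In Grothendieck's connectedness theorem below, the empty set has dimension $-1$.

\begin{theorem}\cite[Expos\'e~XIII, \S2]{SGA2}, \cite{BR}\label{connectedness}
Let $A$ be an $\NN$-graded domain, finitely generated over an algebraically
closed field $A_0$. Let $f_1,\dots,f_t$ be homogeneous of positive degree, and
put $Z=\Proj A/(f_1,\dots,f_t)$. If $Z'\subseteq Z$ is closed and
$\dim Z'\le\dim A-t-3$, then $Z\setminus Z'$ is connected.
\end{theorem}

The last statement combines the Hodge index theorem with Matsusaka's theorem on
numerical equivalence.

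\begin{theorem}\cite[Theorem~9.6.3, Appendix~B]{Kleiman}\label{index}
Let $X$ be a projective variety of dimension $d\ge 2$ with an ample class $H$.
If a line bundle $L$ satisfies $(L\cdot H^{d-1})=(L^2\cdot H^{d-2})=0$, then a
positive power of $L$ is algebraically equivalent to $\calO_X$.
\end{theorem}

\end{document}
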